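\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}
\newtheorem*{theocite}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem*{question}{Question}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\HH}{{\rm H}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\Griff}{{\rm Griff}}
\newcommand{\AJ}{{\rm AJ}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\VV}{{\mathbb V}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\cer}{\nu_{\rm Cer}}

\begin{document}
\title[The Abel--Jacobi image of a very general Jacobian]
{The Ceresa cycle spans the Abel--Jacobi image of the Griffiths group
of a very general Jacobian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a very general complex curve of genus $g\geq 5$. We prove that
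the Abel--Jacobi image of the Griffiths group of its Jacobian has rank one
in each codimension from $2$ to $g-1$. In genus $3$ this rank is known to
be infinite. More generally, every Abel--Jacobi invariant on a power of $C$
comes from divisors on $C$ and from the Ceresa cycle. The proof rests on a
connectivity theorem: apart from the trivial and the standard one, every
irreducible symplectic local system has the same first cohomology on any
variety dominating $\M_g$ as on $\M_g$ itself.
\end{abstract}

\maketitle
\addtocounter{section}{-1}

\section{Introduction}

\subsection{The Ceresa cycle}
Let $X$ be a smooth complex projective variety. Chow groups are taken with
rational coefficients. The Griffiths group
$\Griff^p(X)=\CH^p(X)_{\rm hom}/\CH^p(X)_{\rm alg}$ is usually studied through
the Abel--Jacobi map $\AJ\colon\CH^p(X)_{\rm hom}\to J^p(X)_\QQ$, which induces
$$\overline{\AJ}\colon\Griff^p(X)\to J^p(X)_\QQ/\AJ(\CH^p(X)_{\rm alg}).$$

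Let $C$ be a very general curve of genus $g\geq3$, embedded in its Jacobian
$J$, and let $C^-$ be its image under $-1$. Ceresa \cite{ceresa} showed that
$\overline{\AJ}(C-C^-)\neq0$. In genus $3$ there are many more cycles.

\begin{theocite}[Nori \cite{nori89}, Bardelli \cite{bardelli}]
For $g=3$, the image of $\Griff^2(J)$ under $\overline{\AJ}$ has infinite
dimension.
\end{theocite}

On the other hand, few cycles are defined over the whole moduli space. For a
smooth projective family $\pi\colon{\mathcal C}\to T$ of curves of genus $g$,
and a partition $\lambda$ of $k=|\lambda|$ with at most $g$ parts, let
$\VV_\lambda\subset(R^1\pi_*\QQ)^{\otimes k}$ be the local system attached to the
irreducible representation $V_\lambda$ of ${\rm Sp}_{2g}$. It is a variation of
Hodge structure of weight $k$. The cohomology of the powers of the curve and
of its Jacobian is a sum of Tate twists of the $\VV_\lambda$. For
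$\lambda=(1^3)=(1,1,1)$ one obtains the primitive part of $\HH^3(J)$. The
component of $\AJ(C-C^-)$ in this part does not depend on the embedding of $C$.
It defines a normal function $\cer$ with rational coefficients.

\begin{theocite}[Hain \cite{hain}, after Johnson \cite{johnson}]
Let $g\geq3$ and let $T=\M_g(l)$ be the moduli space of curves with a
structure of level $l\geq3$. Then $\HH^1(T,\VV_\lambda)=0$ for
$\lambda\neq(1^3)$, and the class of $\cer$ is a basis of
$\HH^1(T,\VV_{(1^3)})$.
\end{theocite}

The two theorems are compatible because a cycle on a very general Jacobian
spreads out only over a ramified cover of an open subset of $\M_g$. The
structure of the Torelli group does not control the fundamental group of such
a cover.

\subsection{Vanishing theorems}
This leaves two questions.
\begin{itemize}
\item Which normal functions appear when arbitrary covers of open subsets of
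$\M_g$ are allowed?
\item Does the infinite generation found in genus $3$ persist in higher genus?
\end{itemize}
We answer both for $g\geq5$. Call the family ${\mathcal C}\to T$
\emph{dominant} if $T$ is a smooth connected complex algebraic variety and the
moduli map $T\to\M_g$ is dominant.

\begin{theo}\label{coh}
Let ${\mathcal C}\to T$ be a dominant family of curves of genus $g\geq5$, and
let $|\lambda|\geq2$. Then $\HH^1(T,\VV_\lambda)=0$ for $\lambda\neq(1^3)$, and
the class of $\cer$ is a basis of $\HH^1(T,\VV_{(1^3)})$.
\end{theo}

\begin{cor}
Let $\Gamma$ be any subgroup of finite index in the mapping class group of
genus $g\geq5$, and let $|\lambda|\geq2$. Then $\HH^1(\Gamma,V_\lambda)$ has
dimension $1$ for $\lambda=(1^3)$ and vanishes otherwise.
\end{cor}

Let $F^\bullet$ be the Hodge filtration of
${\mathcal V}=\VV_\lambda\otimes{\mathcal O}_T$, and choose a lattice
$\VV_\ZZ\subset\VV_\lambda$. For $2p>|\lambda|$ put
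$J^p(\VV_\lambda)={\mathcal V}/(F^p+\VV_\ZZ)$. This is the family of
intermediate Jacobians if $2p=|\lambda|+1$. For larger $p$ it receives the
regulators of higher Chow cycles. A \emph{normal function} is a holomorphic
section of $J^p(\VV_\lambda)$ whose local lifts $\tilde\nu$ satisfy
$\nabla\tilde\nu\in\Omega^1_T\otimes F^{p-1}$. We impose no condition at
infinity.

\begin{theo}\label{nf}
In the situation of Theorem~\ref{coh}, let $2p>|\lambda|$ and let $\nu$ be a
normal function with values in $J^p(\VV_\lambda)$. If
$(\lambda,p)=((1^3),2)$, then $\nu$ is a rational multiple of $\cer$ modulo
torsion. Otherwise $\nu$ is torsion.
\end{theo}

The following remarks explain the hypotheses.

\subsubsection{Case $|\lambda|\leq1$}
No bound independent of $T$ exists. Removing divisors from $T$ enlarges
$\HH^1(T,\QQ)$, and marking points on the curves enlarges
$\HH^1(T,\VV_{(1)})$.

\subsubsection{Case $g=3$}
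Both theorems fail, by the theorem of Nori and Bardelli.

\subsubsection{Case $g=4$}
We do not settle this case. The space of infinitesimal invariants that
Proposition~\ref{point} bounds by $1$ has dimension at least
$9\cdot20-20-36\cdot4=16$ in genus $4$.

\subsection{Algebraic cycles}
The answer to the second question is negative.

\begin{theo}\label{cycles}
Let $C$ be a very general curve of genus $g\geq5$, with Jacobian $J$.
\begin{enumerate}
\item[(i)] For $2\leq p\leq g-1$, the image of $\Griff^p(J)$ under
$\overline{\AJ}$ has dimension one. For $p=g-1$ it is spanned by the class of
$C-C^-$.
\item[(ii)] Let $X=C^m$ or $X=J^m$. For all $m$ and $p$, the space
$\AJ(\CH^p(X)_{\rm hom})$ is spanned by the images, under algebraic
correspondences, of $C-C^-$ and of divisors of degree zero on $C$.
\end{enumerate}
\end{theo}

The theorem says nothing about the kernel of $\overline{\AJ}$, which contains
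nonzero one-cycles when $g$ is large \cite{fakhruddin,voisin14}. In
codimension two, Nori \cite{nori93} conjectures that $\overline{\AJ}$ is
injective. For very general Jacobians this now takes the following form.

\begin{question}
Is $\Griff^2(J)$ one-dimensional for a very general curve of genus $g\geq5$?
\end{question}

\subsection{Method}
The reduction to a Koszul complex is that of Green \cite{green} and Voisin for
hypersurfaces, see \cite[Ch.~7]{voisin}. The argument with weights is the one
in Nori's connectivity theorem \cite{nori93}. Over the moduli space of abelian
varieties the Koszul complex is computed by Kostant's theorem, an idea of Nori
developed by Keast and Kerr \cite{kk}. For curves one has only a subspace of
dimension $3g-3$ in the nilpotent Lie algebra concerned, and Kostant's theorem
does not apply.

This subspace is spanned by rank one elements, the Schiffer variations. Rank
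one deformations were used by Collino and Pirola \cite{cp} to evaluate the
infinitesimal invariant of $C-C^-$. Here we choose $g$ Schiffer variations, as
in Petri's analysis of the canonical ideal. They define a maximal torus of
${\rm Sp}_{2g}$, and we solve the cocycle equation weight by weight, for all
$\lambda$ at once.

\section{Proof of Theorem~\ref{coh} and of its Corollary}

\subsection{Reduction to infinitesimal invariants}
We use the analytic topology. Let $K^p$ be the complex
$$F^p\stackrel{\nabla}{\to}\Omega^1_T\otimes F^{p-1}
\stackrel{\nabla}{\to}\Omega^2_T\otimes F^{p-2}\to\cdots$$
attached to $\VV_\lambda$, and put $I^p=\HH^0(T,\cH^1(K^p))$.

\begin{prop}\label{sheaf}
In the situation of Theorem~\ref{coh}, the following holds after replacing $T$
by a dense Zariski open subset. For $2p>|\lambda|$ one has $\cH^0(K^p)=0$.
Moreover $I^p=0$ unless $(\lambda,p)=((1^3),2)$, in which case
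$\dim_\C I^p\leq1$.
\end{prop}

Let us deduce Theorem~\ref{coh}. Restriction to a dense Zariski open subset is
injective on $\HH^1(T,\VV_\lambda)$, so for the upper bounds we may shrink $T$.
Put $k=|\lambda|$. The space $\HH^1(T,\VV_\lambda)$ carries a mixed Hodge
structure of weights at least $k+1$ \cite{saito}. Its Hodge filtration comes
from a filtered logarithmic de Rham complex extending the $K^p$. Hence
$F^p\HH^1$ lies in the image of ${\mathbb H}^1(T,K^p)$, and this group equals
$I^p$ for $2p>k$.

A nonzero mixed Hodge structure of weights at least $k+1$ has $F^p\neq0$ for
$p=[k/2]+1$. This gives the vanishing for $\lambda\neq(1^3)$. For
$\lambda=(1^3)$ the weights are at least $4$ and $F^3=0$. So $\HH^1$ is of type
$(2,2)$, and it has dimension at most one.

After a finite \'etale cover, $T$ dominates $\M_g(3)$. The image of $\pi_1(T)$
in $\pi_1(\M_g(3))$ then has finite index, so pull-back is injective on $\HH^1$.
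By Hain's theorem the class of $\cer$ is nonzero on $T$. This proves
Theorem~\ref{coh}.

For the Corollary, the intersection of $\Gamma$ with the subgroup of level $3$
is the fundamental group of a finite \'etale cover $T$ of $\M_g(3)$. So
$\HH^1(\Gamma,V_\lambda)$ injects into $\HH^1(T,\VV_\lambda)$. The class of
$\cer$ lies in the image, since it is defined on the whole mapping class
group. \qed

\subsection{Reduction to a single curve}\label{single}
Let $C$ be a non-hyperelliptic curve. Write $H=\HH^1(C,\C)=E\oplus U$, with
$E=\HH^{1,0}$ and $U=\HH^{0,1}$. The symplectic form $\langle\ ,\ \rangle$
identifies $U$ with $E^*$. We identify ${\mathfrak{sp}}(H)$ with $S^2H$ by
$$uv\cdot x=\langle u,x\rangle v+\langle v,x\rangle u.$$
The bracket is then the natural action on $S^2H$. Give $E$ degree $1$ and $U$
degree $-1$. The complex representation $V=V_\lambda$ becomes graded,
$V=\bigoplus V_j$, and ${\rm gr}^p_FV=V_{2p-|\lambda|}$.

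Let $\hat C\subset U$ be the affine cone over the canonical curve. Let
$\ft\subset S^2U$ be the span of the squares $y^2$ for $y\in\hat C$. It is an
abelian Lie algebra acting with degree $-2$. By Max Noether's theorem its dual
is $Q=\HH^0(C,K_C^2)$, the space of quadratic functions on $\hat C$. The
differential of the period map identifies $\HH^1(C,T_C)$ with $\ft$.

Let $\HH^0(\ft,V)_j$ be the subspace of $V_j$ killed by $\ft$, and let
$\HH^1(\ft,V)_j$ be the middle cohomology of the Koszul complex
$$V_{j+2}\to Q\otimes V_j\to{\textstyle\bigwedge^2}Q\otimes V_{j-2}.$$
We view $\phi\in Q\otimes V_j$ both as a linear map on $\ft$ and as a quadratic
function on $\hat C$. It is a cocycle if and only if
\begin{equation}\label{cocycle}
z^2\cdot\phi(y)=y^2\cdot\phi(z)\qquad\text{for all }y,z\in\hat C.
\end{equation}
The coboundaries are the functions $y\mapsto y^2\cdot v$.

\begin{prop}\label{point}
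Assume that $g\geq5$ and that the canonical curve is an intersection of
quadrics. Let $|\lambda|\geq2$ and $j\geq-1$.
\begin{enumerate}
\item[(i)] $\HH^0(\ft,V)_j=0$.
\item[(ii)] $\HH^1(\ft,V)_j=0$ unless $\lambda=(1^3)$ and $j=-1$.
\item[(iii)] For $\lambda=(1^3)$ one has $\dim\HH^1(\ft,V)_{-1}\leq1$. If the
cocycle $\phi$ has a nonzero class in this space and $0\neq q\in Q$, then
$q\wedge\phi$ is not in the image of
$Q\otimes V_1\to\bigwedge^2Q\otimes V_{-1}$.
\end{enumerate}
\end{prop}

Let us deduce Proposition~\ref{sheaf}. A general curve of genus $g\geq5$ is not
hyperelliptic, trigonal or a plane quintic. By the Enriques--Babbage theorem
\cite[Ch.~III]{acgh} it satisfies the hypothesis of Proposition~\ref{point}.
Shrink $T$ so that all fibres satisfy it and all Kodaira--Spencer maps
$T_{T,t}\to\ft$ are surjective.

The fibre of $K^p/K^{p+1}$ at $t$ is the Koszul complex of $T_{T,t}$ acting on
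$V$. Its term of degree one has coefficients in $V_j$, where
$j=2p-2-|\lambda|\geq-1$. By (i) its first map is injective. Let $\phi$ be a
$1$-cocycle and let $\kappa$ lie in the kernel of $T_{T,t}\to\ft$. Then $\ft$
kills $\phi(\kappa)$, so $\phi(\kappa)=0$ by (i). The first cohomology of the
fibre is therefore $\HH^1(\ft,V)_j$.

Exactness on fibres implies exactness of the complex of vector bundles.
Descending induction on $p$ now gives $\cH^0(K^p)=0$, and also $\cH^1(K^p)=0$
outside the exceptional case.

Let $(\lambda,p)=((1^3),2)$. Then $\cH^1(K^2)$ injects into
${\mathcal L}=\cH^1(K^2/K^3)$. Shrink $T$ so that the first two maps of the
algebraic complex $K^2/K^3$ have constant rank. Then ${\mathcal L}$ is a vector
bundle of rank at most one, with fibres $\HH^1(\ft,V)_{-1}$.

Take $s,s'\in I^2$ with $s\neq0$. On a small ball where $s$ generates
${\mathcal L}$, represent them by closed sections $\sigma,\sigma'$ of
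$\Omega^1_T\otimes F^1$. Then
$$\sigma'=f\sigma+\nabla a+b$$
with $f$ a holomorphic function, $a\in F^2$ and $b\in\Omega^1_T\otimes F^2$.
Applying $\nabla$ gives $df\wedge\sigma+\nabla b=0$. So at each point
$df\wedge\phi$ is a Koszul coboundary, where $\phi$ is the cocycle defined by
$\sigma$.

Contracting with $\kappa\in\ker(T_{T,t}\to\ft)$ shows that $df(\kappa)\phi$ is
a coboundary, so $df(\kappa)=0$. Restricting to a complement of this kernel and
using (iii), we get $df=0$. Thus $f$ is constant. The section $s'-fs$ of
${\mathcal L}$ vanishes on the ball, hence on $T$. \qed

\subsection{Proof of Proposition~\ref{point}}
Choose general points $e_1,\dots,e_g\in\hat C$. They form a basis of $U$. Let
$\omega_1,\dots,\omega_g$ be the basis of $E$ with
$\langle e_a,\omega_b\rangle=\delta_{ab}$. Write $y=\sum y_ae_a$, and let
$q_{ab}\in Q$ be the function $y_ay_b$. For each index $i$ put
\begin{gather*}
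U_i={\rm span}(e_a:a\neq i),\qquad H_i={\rm span}(e_a,\omega_a:a\neq i),\\
\Gamma_i=\hat C\cap U_i,\qquad
\fs_i={\rm span}(e_i^2,e_i\omega_i,\omega_i^2)\simeq{\mathfrak{sl}}_2.
\end{gather*}
The algebras $\fs_i$ commute with each other. We decompose $V$ into weights
$\mu=\sum\mu_a\varepsilon_a$, where $\omega_a$ has weight $\varepsilon_a$ and
$e_a$ has weight $-\varepsilon_a$. The degree is $\sum\mu_a$. We use two
standard facts.

\begin{enumerate}
\item[(A)] One has
$V=e_i^2\cdot V\oplus\ker\omega_i^2=\omega_i^2\cdot V\oplus\ker e_i^2$. A
nonzero vector of weight $\mu$ killed by $e_ae_b$ has $\mu_a+\mu_b\leq0$; here
$a=b$ is allowed. A vector with $\mu_i=0$ killed by $e_i^2$ or by $\omega_i^2$
is killed by $\fs_i$.
\item[(B)] The vectors of $V_\lambda$ killed by $S^2U$ form the piece of degree
$-|\lambda|$. As a representation of ${\rm GL}(U)$, this piece is the Schur
module $S_\lambda U$.
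\end{enumerate}

By (A), a vector of degree $j\geq-1$ killed by all the $e_a^2$ is zero if
$j>0$. It has weight $0$ if $j=0$, and it is a sum of vectors of weights
$-\varepsilon_c$ if $j=-1$.

Call a vector \emph{$i$-special} if it is killed by $\fs_i$ and by $S^2U_i$.
Its weight components are then $i$-special too. For distinct $i,a,b$ define the
operator
$$\Pi^i_{ab}=(e_ie_a)(\omega_ie_b)-(e_ie_b)(\omega_ie_a)$$
on $V$. It has weight $-\varepsilon_a-\varepsilon_b$.

We need four lemmas, in which the hypotheses of Proposition~\ref{point} are in
force. The first contains the geometry.

\begin{lemma}\label{geom}
\begin{enumerate}
\item[(i)] For $a\neq b$, the functions $q_{ab}$ and $q_{ia},q_{ib}$ with
$i\neq a,b$ are linearly independent.
\item[(ii)] An element of $Q$ vanishing on $\Gamma_i$ is a linear combination
of $q_{i1},\dots,q_{ig}$.
\item[(iii)] For distinct $i,a,b,c$, the restrictions of
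$q_{ab},q_{ac},q_{bc}$ to $\Gamma_i$ are linearly independent.
\end{enumerate}
\end{lemma}

The second treats invariants, both for the curve and for its hyperplane
sections.

\begin{lemma}\label{inv}
Let $v\in V_j$ with $j\geq-1$. If $\ft$ kills $v$, then $S^2U$ kills $v$. If
$\fs_i$ and all $y^2$ with $y\in\Gamma_i$ kill $v$, then $v$ is $i$-special.
\end{lemma}

The last two describe the values of a cocycle.

\begin{lemma}\label{value}
Let $\phi\in Q\otimes V_j$ be a cocycle, with $j\geq-1$. For each $i$ there is a
unique $i$-special vector $w^i\in V_j$ such that
$\phi(e_i)-w^i\in e_i^2\cdot V$.
\end{lemma}

\begin{lemma}\label{special}
Let $i,a,b,c$ be distinct.
\begin{enumerate}
\item[(i)] An $i$-special vector of weight $0$ or $-\varepsilon_c$ killed by
$\Pi^i_{ab}$ is zero.
\item[(ii)] If a nonzero $i$-special vector of weight $-\varepsilon_a$ is
killed by $\Pi^i_{ab}$, then $\lambda=(1^3)$.
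\item[(iii)] For each $l\neq i$ let $v_l$ be $i$-special of weight
$-\varepsilon_l$. If $e_ie_m\cdot v_l=e_ie_l\cdot v_m$ for all $l,m\neq i$, then
all the $v_l$ are zero.
\end{enumerate}
\end{lemma}

We prove the lemmas in section~\ref{lemmas}. Part (i) of the proposition
follows from Lemma~\ref{inv} and (B). For the rest, let $\phi\in Q\otimes V_j$
be a cocycle. The vectors $w^i$ depend only on its class.

\subsubsection{A normal form}
We first subtract a coboundary so that $\phi(e_i)=w^i$ for all $i$. Put
$\psi_i=\phi(e_i)-w^i\in e_i^2\cdot V$. Every $e_a^2$ kills every $w^i$, so
\eqref{cocycle} gives $e_a^2\cdot\psi_i=e_i^2\cdot\psi_a$. Suppose that
$\psi_a=0$ for $a<i$. Let $v$ be the unique vector of $\omega_i^2\cdot V$ with
$e_i^2\cdot v=\psi_i$. For $a<i$ the vector $e_a^2\cdot v$ lies in
$\omega_i^2\cdot V$ and is killed by $e_i^2$, so it is zero. Subtracting the
coboundary of $v$ thus makes $\psi_1,\dots,\psi_i$ vanish, and we conclude by
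induction.

Now define $\rho\in Q\otimes V_j$ by
\begin{equation}\label{normal}
\phi(y)=\rho(y)+\sum_i\sum_{b\neq i}y_iy_b\;\omega_ie_b\cdot w^i.
\end{equation}
By \eqref{cocycle},
$$e_i^2\cdot\phi(y)=y^2\cdot w^i=2\sum_{b\neq i}y_iy_b\;e_ie_b\cdot w^i.$$
Also $[e_i^2,\omega_ie_b]=2e_ie_b$, while $e_a^2$ commutes with $\omega_ie_b$
for $a\neq i$. Hence the values of $\rho$ are killed by all the $e_i^2$. If
$j>0$, then $\rho$ and the $w^i$ vanish, and so does $\phi$. From now on
$j\in\{0,-1\}$. For $j=-1$, a lower index $c$ on $\rho$ or $w^i$ denotes the
component of weight $-\varepsilon_c$.

Since $S^2U_i$ commutes with $\omega_ie_b$ and kills $w^i$, formula
\eqref{normal} gives
\begin{align*}
\tfrac12z^2\cdot\phi(y)={}&\sum_{a<b}z_az_b\;e_ae_b\cdot\rho(y)
+\sum_i\sum_{b\neq i}z_i^2y_iy_b\;e_ie_b\cdot w^i\\
&+\sum_i\sum_{a,b\neq i}z_iz_ay_iy_b\;(e_ie_a)(\omega_ie_b)\cdot w^i.
\end{align*}
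So \eqref{cocycle} becomes the following identity in $\bigwedge^2Q\otimes V$:
\begin{equation}\label{main}
\sum_{a<b}\Bigl(q_{ab}\wedge e_ae_b\cdot(\rho-q_{aa}w^a-q_{bb}w^b)
+\sum_{i\neq a,b}(q_{ia}\wedge q_{ib})\,\Pi^i_{ab}w^i\Bigr)=0.
\end{equation}

\subsubsection{The vectors $w^i$ vanish outside the exceptional case}
\label{wzero}
In \eqref{main}, take the component of weight $-\varepsilon_a-\varepsilon_b$ if
$j=0$, and of weight $-2\varepsilon_a-\varepsilon_b$ if $j=-1$. Only the term
indexed by the pair $\{a,b\}$ contributes. By Lemma~\ref{geom}(i), the
$q_{ia}\wedge q_{ib}$ are linearly independent in $\bigwedge^2(Q/\C q_{ab})$.
Therefore, for all distinct $i,a,b$,
$$\Pi^i_{ab}w^i=0\quad\text{if }j=0,\qquad
\Pi^i_{ab}w^i_a=0\quad\text{if }j=-1.$$
By Lemma~\ref{special}(i) and (ii), all the $w^i$ vanish unless $\lambda=(1^3)$
and $j=-1$.

\subsubsection{If all the $w^i$ vanish, then $\phi=0$}\label{glue}
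In this step $\lambda=(1^3)$ is allowed. We have $\phi=\rho$ and $\rho(e_i)=0$,
and \eqref{main} reads
\begin{equation}\label{short}
\sum_{a<b}q_{ab}\wedge e_ae_b\cdot\rho=0.
\end{equation}
For distinct $a,b,d$, the bracket $[[\omega_d^2,e_de_a],e_de_b]$ is a nonzero
multiple of $e_ae_b$. Hence:
\begin{equation}\label{triangle}
\text{a vector killed by $\omega_d^2$, $e_de_a$ and $e_de_b$ is killed by
$e_ae_b$.}
\end{equation}

Let $j=0$. The terms of \eqref{short} have distinct weights, so
$e_ae_b\cdot\rho=q_{ab}r_{ab}$ for some $r_{ab}\in V$. Choose a third index $d$.
By Lemma~\ref{geom}(i) there is $\xi\in\ft$ with $q_{da}(\xi)=q_{db}(\xi)=0$ and
$q_{ab}(\xi)=1$. Applying \eqref{triangle} to $\rho(\xi)$ gives $r_{ab}=0$. So
$S^2U$ kills the values of $\rho$, and $\rho=0$ by (B).

Let $j=-1$. For distinct $a,b,c$, take the components of \eqref{short} of
weights $-2\varepsilon_c-\varepsilon_a$ and
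$-\varepsilon_a-\varepsilon_b-\varepsilon_c$. They give
\begin{gather}
e_ae_c\cdot\rho_c\in q_{ac}\otimes V,\label{two}\\
q_{ab}\wedge e_ae_b\cdot\rho_c+q_{ac}\wedge e_ae_c\cdot\rho_b
+q_{bc}\wedge e_be_c\cdot\rho_a=0.\label{three}
\end{gather}
By Cartan's lemma, \eqref{three} implies that for some $r^c_{ab}\in V$
\begin{equation}\label{cartan}
e_ae_b\cdot\rho_c\in q_{ab}r^c_{ab}+q_{ac}\otimes V+q_{bc}\otimes V.
\end{equation}

We restrict to the hyperplane section $\Gamma_c$. Let $\ft_c$ be the span of
the $y^2$ with $y\in\Gamma_c$. For $\xi\in\ft_c$ and distinct $a,b\neq c$,
$$e_ae_c\cdot\rho_c(\xi)=0,\qquad
e_ae_b\cdot\rho_c(\xi)=q_{ab}(\xi)\,r^c_{ab}.$$
Choose a fourth index $d$. By Lemma~\ref{geom}(iii) there is $\xi\in\ft_c$ with
$q_{da}(\xi)=q_{db}(\xi)=0$ and $q_{ab}(\xi)=1$. By (A), $\omega_d^2$ kills
$\rho_c(\xi)$, so \eqref{triangle} gives $r^c_{ab}=0$. Thus $S^2U$ kills
$\rho_c(\ft_c)$, and $\rho_c$ vanishes on $\Gamma_c$ by (B).

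By Lemma~\ref{geom}(ii), and since $\rho_c(e_c)=0$, we can write
$$\rho_c=\sum_{i\neq c}q_{ic}\,v^i_c,$$
with $v^i_c$ of weight $-\varepsilon_c$ and killed by all the $e_a^2$. For fixed
$c$ the $q_{ic}$ are linearly independent. So \eqref{two} and \eqref{cartan}
show that $v^i_c$ is killed by $e_ae_b$ whenever $a,b\neq i$. Hence $v^i_c$ is
$i$-special. Finally, put $a=i$ in \eqref{three}. The coefficient of
$q_{ib}\wedge q_{ic}$ gives $e_ie_b\cdot v^i_c=e_ie_c\cdot v^i_b$. By
Lemma~\ref{special}(iii) all the $v^i_c$ vanish, so $\rho=0$.

Together with section~\ref{wzero}, this proves part (ii) of the proposition.

\subsubsection{The exceptional case}
Let $\lambda=(1^3)$ and $j=-1$. Then $V$ is the kernel of the contraction
$\bigwedge^3H\to H$. Put $\theta_i=\omega_i\wedge e_i$ and
$\theta=\sum\theta_i$. For $z\in U$ let $\iota_z$ be the antiderivation of
$\bigwedge H$ extending $\langle z,\ \rangle$. The operators $\iota_z$ and
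$z'\wedge$, for $z,z'\in U$, all anticommute. Moreover $\iota_z\theta=z$, and
$z^2$ acts as $2z\wedge\iota_z$.

The $\fs_i$-invariants of $\bigwedge^3H$ are
$\bigwedge^3H_i\oplus\theta_i\wedge H_i$. By (B), applied to
${\mathfrak{sp}}(H_i)$, those of degree $-1$ killed by $S^2U_i$ form
$(\theta-\theta_i)\wedge U_i\oplus\theta_i\wedge U_i$. The contraction sends
$\theta_i\wedge u$ to $u$ and $\theta\wedge u$ to $(g-1)u$. Therefore
$$w^i=((g-1)\theta_i-\theta)\wedge u_i\qquad\text{for some }u_i\in U_i.$$

Put $\beta(y)=\iota_y\phi(y)/(g-2)$. This is a section of
$K_C^3\otimes\bigwedge^2U$ depending only on the class of $\phi$. Both
$\iota_{e_i}$ and $e_i\wedge$ kill $e_i^2\cdot V$, so
$$\beta(e_i)=e_i\wedge u_i,\qquad e_i\wedge\phi(e_i)=-\theta\wedge\beta(e_i).$$
If $\beta=0$, then all the $w^i$ vanish, and the class of $\phi$ is zero by
section~\ref{glue}. Since $e_1$ is a general point of $\hat C$, we also get
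$y\wedge\beta(y)=0$ and $y\wedge\phi(y)=-\theta\wedge\beta(y)$ on all of
$\hat C$. It follows that for $y\in\hat C$ and $z\in U$
\begin{equation}\label{beta}
z\wedge\iota_y\phi(y)=(g-2)\,z\wedge\beta(y),\qquad
y\wedge\iota_z\phi(y)=z\wedge\beta(y).
\end{equation}
In particular $y^2\cdot\phi(y)=0$.

Let $y(t)$ be a local lift to $\hat C\setminus0$ of the canonical embedding. The
function $y(s)^2\cdot\phi(y(t))$ is symmetric in $s,t$ and vanishes for $s=t$.
So its derivative in $s$ vanishes for $s=t$. By \eqref{beta} this means
$$(g-1)\,\dot y\wedge\beta(y)=0.$$
Thus $\beta(y)$ is proportional to $y\wedge\dot y$ at every point. The Wronskian
$y\wedge dy$ is a nowhere vanishing section of $K_C^3\otimes\bigwedge^2U$, so
$\beta$ is a constant multiple of it. This proves
$\dim\HH^1(\ft,V)_{-1}\leq1$.

Suppose that $\beta\neq0$ and that, for some $q\in Q$ and $b\in Q\otimes V_1$,
$$q(z)\phi(y)-q(y)\phi(z)=z^2\cdot b(y)-y^2\cdot b(z).$$
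The operator $z\wedge\iota_y$ kills the right side. By \eqref{beta} we obtain
$$(g-2)\,q(z)\;z\wedge\beta(y)=q(y)\;y\wedge\beta(z).$$
Two general tangent lines of a non-planar complex curve are disjoint. So
$z\wedge y\wedge\dot y$ and $y\wedge z\wedge\dot z$ are linearly independent for
general $y,z$. Hence $q=0$, which proves part (iii). \qed

\subsection{Proof of the Lemmas}\label{lemmas}

\subsubsection{Proof of Lemma~\ref{geom}}
Let $x_l\in C$ be the image of $e_l$. The hyperplane $U_i$ is spanned by $g-1$
general points of $\hat C$, so it is a general hyperplane. By the general
position theorem \cite[Ch.~III]{acgh}, the form $\omega_i$ has $2g-2$ simple
zeros, any $g-1$ of which are linearly independent. A quadratic differential
vanishing at these zeros is divisible by $\omega_i$. This proves (ii).

By general position, the common zeros of $\omega_a$ and $\omega_b$ form the
divisor $D=\sum_{l\neq a,b}x_l$. Riemann--Roch gives $h^0(D)=1$. If
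$\omega_a\alpha=\omega_b\alpha'$ with $\alpha,\alpha'\in E$, then the function
$\alpha/\omega_b=\alpha'/\omega_a$ has poles bounded by $D$, so it is constant.
This proves (i).

By (ii), assertion (iii) says that $q_{ab},q_{ac},q_{bc},q_{i1},\dots,q_{ig}$
are linearly independent. This is an open condition on $(x_1,\dots,x_g)$.
Suppose that it fails at a general point of $C^g$ for one choice of indices. By
symmetry it then fails there for all choices.

Fix $i$. Let $\Gamma'\subset\hat C$ consist of one nonzero vector over each of
the $g-1$ zeros of $\omega_i$ other than the $x_l$. By general position, no
$y_l$ with $l\neq i$ vanishes at a point of $\Gamma'$. Dividing the relations by
$y_ay_by_c$, we see that any three of the functions $1/y_l$ on $\Gamma'$ are
linearly dependent. No two are proportional, because $\Gamma'$ spans $U_i$. So
there are pairwise non-proportional linear forms $\ell_l$ on $\C^2$ and a map
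$\tau\colon\Gamma'\to\C^2$ with $1/y_l=\ell_l(\tau(y))$.

The rational normal curve $\tau\mapsto[1/\ell_l(\tau)]_{l\neq i}$ has degree
$g-2$ and passes through all $2g-2$ zeros of $\omega_i$. Every quadric
containing $C$ therefore contains it. This is impossible, since it lies in a
hyperplane and $C$ is an intersection of quadrics. \qed

\subsubsection{Proof of Lemma~\ref{inv}}
In the first case let $y$ run through $\hat C$ and the indices through
$\{1,\dots,g\}$. In the second case let $y$ run through $\Gamma_i$ and omit the
index $i$. In both cases $v$ is killed by all of $e_1^2,\dots,e_g^2$, and
$$\sum_{a<b}y_ay_b\;e_ae_b\cdot v=0.$$
If $j>0$, then $v=0$. If $j=0$, the terms have distinct weights, so
$e_ae_b\cdot v=0$.

If $j=-1$, write $v=\sum v_c$ with $v_c$ of weight $-\varepsilon_c$. The
component of weight $-2\varepsilon_a-\varepsilon_b$ gives $e_ae_b\cdot v_a=0$.
The component of weight $-\varepsilon_a-\varepsilon_b-\varepsilon_c$ gives
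$$y_ay_b\;e_ae_b\cdot v_c+y_ay_c\;e_ae_c\cdot v_b+y_by_c\;e_be_c\cdot v_a=0.$$
By Lemma~\ref{geom}(iii), $e_ae_b\cdot v_c=0$. \qed

\subsubsection{Proof of Lemma~\ref{value}}
We first prove the following, for $a\neq i$.
\begin{enumerate}
\item[($*$)] If $v\neq0$ has weight $\mu$, is killed by $\omega_i^2$ and
$e_a^2$, and satisfies $e_ie_a\cdot v\in e_i^2\cdot V$, then
$\mu_i+\mu_a\leq0$.
\end{enumerate}
Let $R\in\C\omega_i^2$ and $L\in\C e_i^2$ be the raising and lowering operators
of a standard basis of $\fs_i$. Put $X=e_ie_a$ and $Y=[R,X]\in\C\omega_ie_a$.
Then $[L,Y]=X$, $[R,Y]=0$ and $[X,Y]\in\C e_a^2$. Let $m=\mu_i\geq0$ and
$v'=Yv/(m+1)$. The vector $Xv-Lv'$ is killed by $R$ and lies in $LV$, so
$Xv=Lv'$. It follows that
$$(m+1)Xv'=YXv=YLv'=LYv'-Xv',$$
and so $Xv'\in LV$. Thus $v'$, if nonzero, satisfies the hypotheses of ($*$)
with the same value of $\mu_i+\mu_a$. Since $Y$ is nilpotent, we may assume
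$v'=0$. Then $Xv=0$, and (A) gives ($*$).

By \eqref{cocycle}, the class of $\phi(e_i)$ in $V/e_i^2\cdot V$ is killed by
$\ft$. Represent it by $w\in\ker\omega_i^2$. Write $w=\sum_{m\geq0}w_{(m)}$,
where the weights of $w_{(m)}$ have $\mu_i=m$. For $y\in\hat C$ put
$y'=y-y_ie_i$. Then for all $m\geq0$
\begin{equation}\label{ladder}
y'^2\cdot w_{(m)}+2y_i\;e_iy'\cdot w_{(m+1)}\in e_i^2\cdot V.
\end{equation}
For $y\in\Gamma_i$ the left side is $y^2\cdot w_{(m)}$. It lies in
$\ker\omega_i^2$, so it is zero. In particular $e_a^2\cdot w_{(m)}=0$ for
$a\neq i$. Also $w_{(0)}$ is $i$-special by Lemma~\ref{inv}.

Suppose that $S^2U_i$ kills $w_{(m)}$. The vectors $y'$ with $y_i\neq0$ span
$U_i$, so \eqref{ladder} gives $e_ie_a\cdot w_{(m+1)}\in e_i^2\cdot V$ for all
$a\neq i$. By ($*$), a nonzero weight component of $w_{(m+1)}$ would have
$\mu_a\leq-(m+1)$ for all $a\neq i$. Its degree would be at most
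$(2-g)(m+1)<-1$. Hence $w_{(m+1)}=0$. By induction $w=w_{(0)}$. Uniqueness
follows from (A). \qed

\subsubsection{Proof of Lemma~\ref{special}}
For $u\in U_i$ put $X_u=e_iu$ and $Y_u=\omega_iu$. We abbreviate $X_{e_a}$ to
$X_a$, and similarly for other symbols. These operators preserve the subspace of
$V$ killed by $S^2U_i$. They commute on it, since their brackets lie in
$S^2U_i$. All computations below take place in this subspace. Put
$\Pi_{uu'}=X_uY_{u'}-X_{u'}Y_u$, so that $\Pi_{ab}=\Pi^i_{ab}$.

Apply (B) to the ${\mathfrak{sp}}(H_i)$-module $V^{\fs_i}$. It shows that an
$i$-special vector of weight $0$ is invariant under ${\mathfrak{sp}}(H_i)$. It
also shows that one of weight $-\varepsilon_l$ is $f(e_l)$ for an equivariant
map $f\colon H_i\to V^{\fs_i}$. The group ${\rm GL}(U_i)$ acts compatibly on
$X$, $Y$ and $f$. So an identity among them that holds for one linearly
independent tuple in $U_i$ holds for all tuples.

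We claim the following.
\begin{enumerate}
\item[($**$)] If $v$ is $i$-special of weight $0$ or $-\varepsilon_c$, and
$\Pi_{ab}^nv=0$, then $X_b^nv=0$.
\end{enumerate}
Suppose not, and let $r\geq n$ be maximal with $v'=X_b^rv\neq0$. The operator
$\omega_be_a$ kills $v$, and $[\omega_be_a,X_b]=-X_a$. Applying it to
$X_b^{r+1}v=0$ gives $X_av'=0$.

The weight of $v'$ has $\mu_i-\mu_a=-r$, and $Y_a$ is a root vector for
$\varepsilon_i-\varepsilon_a$. Hence $v''=Y_a^rv'$ is nonzero. It has $\mu_i=0$,
and
$$e_i^2\cdot v''=2rY_a^{r-1}X_av'=0.$$
So $v''$ is $\fs_i$-invariant. The map $P\mapsto Pv$ from
$\C[X_a,Y_a,X_b,Y_b]$ to $V$ is $\fs_i$-equivariant. The invariant polynomials
of degree $2r$ are the multiples of $\Pi_{ab}^r$. Thus $v''$ is a multiple of
$\Pi_{ab}^rv=0$. This contradiction proves ($**$).

(i) By ($**$), $X_bv=0$. If $v$ has weight $0$, equivariance gives $X_uv=0$ for
all $u\in U_i$. If $v=f(e_c)$, it gives $X_uf(u')=0$ for all $u,u'\in U_i$. In
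both cases $S^2U$ kills $v$. Since $|\lambda|\geq2$, (B) gives $v=0$.

(ii) Write the vector as $f(e_a)$, with $f\neq0$. By equivariance
$\Pi_{uu'}f(u)=0$, so $\Pi_{uu'}f(u'')$ is alternating in $u,u',u''$. Hence
$$\Pi_{ab}^2f(e_c)=-\Pi_{ab}\Pi_{cb}f(e_a)=-\Pi_{cb}\Pi_{ab}f(e_a)=0.$$
By ($**$), $X_b^2f(e_c)=0$. Equivariance and polarization give
$X_uX_{u'}f(u'')=0$ for all $u,u',u''$. So the vectors $\Pi_{uu'}f(u'')$ are
killed by $e_iU_i$. They are also killed by $\fs_i$ and $S^2U_i$, hence by
$S^2U$. By (i) they are not all zero.

By (B), $|\lambda|=3$. These vectors lie in the part of $S_\lambda U$ where
$\mu_i=0$, which is $S_\lambda U_i$. They span a copy of $\bigwedge^3U_i$, so
$\lambda=(1^3)$.

(iii) Write $v_l=f_l(e_l)$. By equivariance, $X_uf_l(u')=X_{u'}f_m(u)$ for
$l\neq m$. Using three indices,
$$X_uf_c(u')=X_{u'}f_b(u)=X_uf_a(u')=X_{u'}f_c(u).$$
Applying $\omega_i^2$ gives the same symmetry for $Y$. As the $X$ and $Y$
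commute, $X_uY_{u'}f_c(u'')$ is symmetric in $u,u',u''$. Thus
$\Pi_{ab}f_c(e_c)=0$, and $v_c=0$ by (i). The index $c\neq i$ was arbitrary.
\qed

\section{Proof of Theorem~\ref{nf}}
A normal function vanishing on a dense open subset vanishes everywhere. So we
may shrink $T$ as in Proposition~\ref{sheaf}. If $\tilde\nu$ is a local lift of
$\nu$, then $\nabla\tilde\nu$ is a closed section of
$\Omega^1_T\otimes F^{p-1}$. Its class does not depend on the lift, and defines
Green's infinitesimal invariant $\delta\nu\in I^p$. Up to sign, the image of
$\delta\nu$ under $I^p={\mathbb H}^1(T,K^p)\to\HH^1(T,\VV_\lambda\otimes\C)$ is
the cohomology class of $\nu$, which is rational.

Suppose first that $\delta\nu=0$. Then $\nu$ has flat local lifts. They are
unique modulo $\VV_\ZZ$, because $\cH^0(K^p)=0$. Let $v$ be the value of one of
them at a base point. Then $\gamma v-v$ is integral for every
$\gamma\in\pi_1(T)$. The monodromy group has finite index in
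${\rm Sp}_{2g}(\ZZ)$, so it has no nonzero invariants in $V_\lambda$. Hence $v$
is the unique solution of a system of linear equations with rational
coefficients. So $v$ is rational, and $\nu$ is torsion.

By Proposition~\ref{sheaf}, this proves the theorem unless
$(\lambda,p)=((1^3),2)$. In that case the class of $\cer$ is nonzero by
Theorem~\ref{coh}, so $\delta\cer$ spans $I^2$. Write $\delta\nu=c\,\delta\cer$
with $c\in\C$. Comparing cohomology classes shows that $c\in\QQ$. The previous
paragraph then applies to a suitable integral multiple of $\nu-c\,\cer$. \qed

\section{Proof of Theorem~\ref{cycles}}
Let $X=C^m$ or $J^m$. Decompose
$$\HH^{2p-1}(X,\QQ)=\bigoplus_\lambda V_\lambda\otimes M_\lambda$$
under ${\rm Sp}_{2g}$. Here $|\lambda|$ is odd and the multiplicity spaces
$M_\lambda$ are of Tate type. The same decomposition holds in families. Writing
$J(V_\lambda)$ for the intermediate Jacobian of $V_\lambda$, we get
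$J^p(X)_\QQ=\bigoplus J(V_\lambda)_\QQ\otimes M_\lambda$. We show that for very
general $C$
\begin{equation}\label{image}
\AJ(\CH^p(X)_{\rm hom})=\bigl({\rm Pic}^0(C)_\QQ\otimes M_{(1)}\bigr)
\oplus\bigl(\cer(C)\otimes M_{(1^3)}\bigr).
\end{equation}

Consider the finite fibre products of the relative Hilbert schemes of the
varieties $C^m$ and $J^m$ over $\M_g(3)$. They have countably many irreducible
components. Choose $C$ outside the images of the components that do not
dominate $\M_g(3)$. Choose it also outside the locus where $\cer$ is torsion,
as Ceresa's theorem allows.

Let $Z$ be a homologically trivial cycle on $X$. Its components define a point
of a dominant component of one of these schemes. Resolving singularities, we
obtain a dominant family ${\mathcal C}\to T$ and a family of homologically
trivial cycles having $Z$ as a member. By Griffiths' theorem
\cite[Ch.~7]{voisin}, the Abel--Jacobi invariants of a multiple of these cycles
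form a normal function. Theorem~\ref{nf}, applied to its components, gives the
inclusion $\subset$ in \eqref{image}.

Conversely, consider a product of copies of $C$ and $J$. By the first
fundamental theorem of invariant theory, its ${\rm Sp}_{2g}$-invariant
cohomology classes are polynomials in divisor classes. So every equivariant map
from $\HH^1(C)$ or $\HH^{2g-3}(J)$ to $\HH^{2p-1}(X)$ is induced by an algebraic
correspondence. Applying these to divisors of degree zero and to $C-C^-$, we
obtain the whole right side of \eqref{image}. This proves (ii).

The first summand of \eqref{image} comes from algebraically trivial cycles. The
second is countable. A holomorphic map from a connected curve to a torus with
countable image is constant, so algebraically trivial cycles have no component
in the second summand. The image of $\overline{\AJ}$ is therefore isomorphic to
$M_{(1^3)}$. For $X=J$ and $2\leq p\leq g-1$, the Lefschetz decomposition shows
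that $M_{(1^3)}$ has dimension one. This proves (i). \qed

\begin{thebibliography}{99}

\bibitem{acgh} E.~Arbarello, M.~Cornalba, P.~Griffiths, J.~Harris,
\emph{Geometry of algebraic curves I}, Springer, 1985.

\bibitem{bardelli} F.~Bardelli, \emph{Curves of genus three on a general
abelian threefold and the non-finite generation of the Griffiths group},
Lecture Notes in Math. 1399, Springer, 1989, 10--26.

\bibitem{ceresa} G.~Ceresa, \emph{$C$ is not algebraically equivalent to $C^-$
in its Jacobian}, Ann. of Math. 117 (1983), 285--291.

\bibitem{cp} A.~Collino, G.~P.~Pirola, \emph{The Griffiths infinitesimal
invariant for a curve in its Jacobian}, Duke Math. J. 78 (1995), 59--88.

\bibitem{fakhruddin} N.~Fakhruddin, \emph{Algebraic cycles on generic abelian
varieties}, Compositio Math. 100 (1996), 101--119.

\bibitem{green} M.~Green, \emph{Griffiths' infinitesimal invariant and the
Abel--Jacobi map}, J. Differential Geom. 29 (1989), 545--555.

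\bibitem{hain} R.~Hain, \emph{Torelli groups and geometry of moduli spaces of
curves}, in Current topics in complex algebraic geometry, MSRI Publ. 28,
Cambridge Univ. Press, 1995, 97--143.

\bibitem{johnson} D.~Johnson, \emph{The structure of the Torelli group III},
Topology 24 (1985), 127--144.

\bibitem{kk} R.~Keast, M.~Kerr, \emph{Normal functions over locally symmetric
varieties}, SIGMA 14 (2018), paper 116.

\bibitem{nori89} M.~Nori, \emph{Cycles on the generic abelian threefold},
Proc. Indian Acad. Sci. Math. Sci. 99 (1989), 191--196.

\bibitem{nori93} M.~Nori, \emph{Algebraic cycles and Hodge theoretic
connectivity}, Invent. Math. 111 (1993), 349--373.\bibitem{saito} M.~Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math.
Sci. 26 (1990), 221--333.

\bibitem{voisin} C.~Voisin, \emph{Hodge theory and complex algebraic geometry
II}, Cambridge Univ. Press, 2003.

\bibitem{voisin14} C.~Voisin, \emph{Infinitesimal invariants for cycles modulo
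algebraic equivalence and $1$-cycles on Jacobians}, Algebraic Geometry 1
(2014), 140--165.

\end{thebibliography}
\end{document}
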